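\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,(\mathrm{mod}\,\,#1)}
\DeclareMathOperator{\mes}{mes}

\def\bfa{{\mathbf a}}\def\bfd{{\mathbf d}}\def\bfn{{\mathbf n}}
\def\bfu{{\mathbf u}}\def\bfx{{\mathbf x}}\def\bfy{{\mathbf y}}\def\bfz{{\mathbf z}}
\def\calA{{\mathcal A}}\def\calE{{\mathcal E}}\def\calF{{\mathcal F}}
\def\calM{{\mathcal M}}\def\calP{{\mathcal P}}\def\calZ{{\mathcal Z}}
\def\dbC{{\mathbb C}}\def\dbQ{{\mathbb Q}}\def\dbR{{\mathbb R}}
\def\dbT{{\mathbb T}}\def\dbZ{{\mathbb Z}}
\def\grJ{{\mathfrak J}}\def\grm{{\mathfrak m}}\def\grM{{\mathfrak M}}\def\grS{{\mathfrak S}}
\def\alp{{\alpha}}\def\bfalp{{\boldsymbol \alpha}}
\def\bet{{\beta}}\def\bfbet{{\boldsymbol \beta}}
\def\kap{{\kappa}}\def\lam{{\lambda}}\def\tet{{\theta}}\def\Tet{{\Theta}}
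\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Diagonal equations at the convexity barrier]{Pairs of diagonal equations, one cubic and one quadratic, at the convexity barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D72, 11P55, 11L07, 11L15}
\keywords{Weyl sums, Hardy--Littlewood method, critical exponent}

\begin{abstract}
We show that the tenth moment of the exponential sum of length $X$ with argument $\alp x^3+\bet x^2$ has the exact order $X^5$, and that on the minor arcs square-root cancellation persists beyond this critical moment. The same holds for the Vinogradov system without its linear equation in every degree $k\ge 3$. We deduce that a pair of diagonal forms in ten variables, one cubic and one quadratic, satisfying natural local hypotheses, represents all but finitely many of the pairs of integers that it represents locally. Also, the pairs that are simultaneously sums of five cubes and five squares have positive density.
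\end{abstract}
\maketitle

\section{Introduction}
A system of diagonal equations of total degree $D$, in $s$ variables of size $X$, should have about $X^{s-D}$ solutions, while its generating function is typically of size $X^{s/2}$. The circle method is therefore normally confined to the range $s>2D$, a restriction known as the convexity barrier. For a pair of equations, one cubic and one quadratic, this range is $s\ge 11$, and it was reached by Wooley \cite{Woo2015}. Our subject is the case of ten variables, in which the expected main term is no larger than a typical value of the generating function.

Let $a_i$ and $b_i$ be non-zero integers, and write
$$\Tet(\bfx)=a_1x_1^3+\ldots+a_{10}x_{10}^3\quad\text{and}\quad \Phi(\bfx)=b_1x_1^2+\ldots+b_{10}x_{10}^2.$$
We consider the simultaneous equations
\begin{equation}\label{1.1}
\Tet(\bfx)=m,\quad \Phi(\bfx)=n,
\end{equation}
and call the pair $(m,n)\in\dbZ^2$ {\it admissible} when these are soluble in $\dbZ_p$ for every prime $p$.

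\begin{theorem}\label{theorem1.1}
Suppose that the system $\Tet(\bfx)=\Phi(\bfx)=0$ has a non-singular real solution, and a non-zero solution in each $p$-adic field. Then for all but finitely many admissible pairs $(m,n)$, the equations (\ref{1.1}) have infinitely many integral solutions.
\end{theorem}

Behind this theorem is an asymptotic formula. For each large $X$, the number of solutions of (\ref{1.1}) with $1\le x_i\le X$ agrees with the Hardy--Littlewood prediction to within $\eta X^5$, except for $O_\eta(1)$ pairs $(m,n)$. Theorem \ref{theorem6.1} below gives this conclusion for systems of degrees $2,\ldots,k$ in $k^2+k-2$ variables. We stress that our argument bounds the number of exceptions without locating them. In particular, we do not exclude the pair $(0,0)$, and so we do not prove the Hasse principle for the homogeneous system in ten variables.

There are similar conclusions for the simultaneous Waring problem
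\begin{equation}\label{1.2}
x_1^3+\ldots+x_s^3=m,\quad x_1^2+\ldots+x_s^2=n,
\end{equation}
to be solved in natural numbers. Solubility requires that $1\le n^3/m^2\le s$, and when $s\ge2$ the number of such pairs with $m\le N$ has order $N^{5/3}$.

\begin{theorem}\label{theorem1.2}
Let $N$ be large.
\begin{enumerate}
\item[(i)] When $s=5$, the system (\ref{1.2}) is soluble for $\gg N^{5/3}$ pairs $(m,n)$ with $m\le N$.
\item[(ii)] When $s=10$ and $\eta>0$, the system (\ref{1.2}) is soluble for all but $O_\eta(\log N)$ of the admissible pairs with $1\le m\le N$ and $1+\eta\le n^3/m^2\le 10-\eta$.
\end{enumerate}
\end{theorem}

The number five in part (i) is plainly least possible. The analogous assertion for a single cubic equation would be that sums of three positive cubes have positive density.

These theorems rest on new mean value estimates, which we prove in every degree. Let $k\ge 3$, and put
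$$K=\tfrac12k(k+1)\quad\text{and}\quad \kap=K-1.$$
Writing $e(z)=e^{2\pi iz}$, we define
$$f(\bfalp)=\sum_{1\le x\le X}e(\alp_2x^2+\ldots+\alp_kx^k)\quad\text{and}\quad T_{s,k}(X)=\int_{[0,1)^{k-1}}|f(\bfalp)|^{2s}\d\bfalp .$$

\begin{theorem}\label{theorem1.3}
When $k\ge 3$ and $s>0$, one has $T_{s,k}(X)\asymp X^s+X^{2s-\kap}$. In particular, one has $T_{5,3}(X)\asymp X^5$.
\end{theorem}

The essential case is the critical exponent $s=\kap$. Wooley \cite[Theorem 1.3]{Woo2015} proved that $T_{5,3}(X)\ll X^{31/6+\eps}$, and Brandes and Wooley \cite{BW2017} obtained $T_{s,k}(X)\ll X^{s+\eps}$ for natural numbers $s\le (k^2-1)/2$. Very recently, Wooley \cite[Theorem 1.1]{Woo2026a} established the main conjecture in the form
\begin{equation}\label{1.3}
T_{s,k}(X)\ll X^{s+\eps}+X^{2s-\kap},
\end{equation}
using a bivariate mean value theorem from \cite{GZK2020, Woo2026b}. Our proof is independent of (\ref{1.3}) and of the latter theorem. The factor $X^\eps$ in (\ref{1.3}) cannot be removed when $k=2$, since $T_{2,2}(X)\asymp X^2\log X$. Our method does not address the corresponding question for the complete Vinogradov system.

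Theorem \ref{theorem1.1} needs more than the removal of this factor. We must show that values of $f(\bfalp)$ lying between $X^{1/2}$ and $X$ are rarer than the critical moment alone would imply.

\begin{theorem}\label{theorem1.4}
Let $k\ge 3$, and put $\sigma=1/(6K+6)$. When $1\le R\le X$, one has
$$\mes\bigl\{\bfalp\in[0,1)^{k-1}:|f(\bfalp)|^2\ge RX\bigr\}\ll R^{\eps-\kap}\min\{R,X/R\}^{-\sigma}.$$
\end{theorem}

It follows that on the minor arcs, the sum $f(\bfalp)$ exhibits square-root cancellation, with no loss at all, in a moment of order larger than $2\kap$ (see (\ref{6.2}) below).

We next describe the argument. The shifting device of \cite{Woo2015} relates $f(\bfalp)$ to a complete Weyl sum, weighted by the number $N(\psi)$ of integers $z\in[1,X]$ at which a polynomial $\psi$ of degree $k-1$ satisfies $\|\psi(z)\|\le 1/X$. The estimate (\ref{1.3}) corresponds to a bound $X^\eps n^{-K}$ for the measure of the set on which $N(\psi)\ge n$. Our new idea is to multiply $\psi$ by a prime $\ell$ of size $P$. This enlarges measures by a factor of about $P^k$, and widens the tolerance from $1/X$ to $P/X$. Decoupling shows that the wider tolerance costs essentially the same factor $P^k$, so that a single prime gains nothing. However, the images arising from different primes are almost disjoint, because any $k+1$ of the small fractional parts determine an integer that $\ell$ must divide. We thereby save nearly a factor $n$, unless these integers tend to vanish, and in that case $\psi$ is close to a rational polynomial.

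In \S2 we prove a weighted decoupling inequality. It is a $p$-adic form of the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW2020}, in a weighted formulation like that of Carbery, Iliopoulou and Wang \cite{CIW2024}. We apply it to small fractional parts in \S3, in the spirit of the incidence estimates of Gan, Guo and Wang \cite{GGW2024}. The dilation argument occupies \S4, and its use of many primes is reminiscent of Gallagher's larger sieve \cite{Gal1971}. Theorem \ref{theorem1.4} is proved in \S5. In \S6 we apply the circle method and prove Theorem \ref{theorem1.3}, treating the minor arcs through moments of their Fourier coefficients, as Br\"udern and Wooley \cite{BW2014} do. Theorems \ref{theorem1.1} and \ref{theorem1.2} follow in \S7.

Throughout, $X$ is a natural number, and statements involving $\eps$ are asserted for each sufficiently small $\eps>0$. Implicit constants may depend on $k$, $s$, $\eps$ and the coefficients of the equations at hand, but never on $X$. We write $\|\tet\|$ for the distance from $\tet$ to the nearest integer. We denote by $\dbT_d$ the group of real polynomials of degree at most $d$, taken modulo those with integer coefficients. This is a torus of dimension $d+1$, and integrals over it are with respect to Haar probability measure. We often use the fact that a continuous surjective homomorphism of tori preserves this measure.

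\section{A weighted decoupling inequality}
In this section we fix an integer $d\ge 2$ and a prime $\varpi>d$, and put $t=d(d+1)$. The only deep result that we use is the following $p$-adic form of the main conjecture in Vinogradov's mean value theorem \cite{BDG2016, Woo2016, Woo2019}.

\begin{lemma}\label{lemma2.1}
For each $\eps>0$ there is a natural number $b$ with the following property. Put $B=db$, let $(a_y)$ be a finitely supported complex sequence, and write
$$S(\bfu)=\sum_ya_ye\bigl((u_1y+\ldots+u_dy^d)/\varpi^B\bigr).$$
Let $S_\zeta$ be the subsum with $y\equiv\zeta\mmod{\varpi^b}$. Then
$$\|S\|_t^2\le\varpi^{b\eps}\sum_{\zeta=1}^{\varpi^b}\|S_\zeta\|_t^2,$$
the norms being taken with respect to the uniform probability measure on $(\dbZ/\varpi^B\dbZ)^d$.
\end{lemma}

\begin{proof}
Discard the classes $\zeta$ for which $S_\zeta$ vanishes identically. For the others, let $\rho_\zeta^2$ be the sum of $|a_y|^2$ over the class. When $b$ is large, it follows from \cite[Theorem 3.1 and Corollary 3.2]{Woo2019} that
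$$\|S\|_t^t\le\varpi^{b\eps}\Bigl(\sum_\zeta\rho_\zeta^2\Bigr)^{t/2-1}\sum_\zeta\rho_\zeta^{2-t}\|S_\zeta\|_t^t.$$
Adding a constant to $a_y$ and subtracting it from $a_{y+\varpi^B}$ changes none of the sums $S_\zeta$. We may therefore arrange that $\rho_\zeta=\Lambda\|S_\zeta\|_t$ for every $\zeta$, with a single large number $\Lambda$, and the lemma follows.
\end{proof}

Fix $\eps$, and let $b$ and $B$ be as above. Let $v\ge0$ be an integer, and put $Q=\varpi^{v+B}$. When $m$ is a power of $\varpi^b$ and $\xi\in\dbZ$, denote by $\Gamma(\xi,m)$ the finite subgroup of $\dbT_d$ formed by the polynomials
\begin{equation}\label{2.1}
Q^{-1}\sum_{j=0}^du_j\Bigl(\frac{z-\xi}{m}\Bigr)^j\quad (u_0,\ldots,u_d\in\dbZ).
\end{equation}
This group depends on $\xi$ only modulo $m$, and
\begin{equation}\label{2.2}
\Gamma(\xi,m)\subseteq\Gamma(\xi',m\varpi^b)\quad\text{when}\quad\xi'\equiv\xi\mmod m.
\end{equation}
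Let $E_{\xi,m}$ be the operator that averages a function on $\dbT_d$ over the cosets of $\Gamma(\xi,m)$. It is self-adjoint, and it either fixes or annihilates each character.

\begin{lemma}\label{lemma2.2}
Let $h$ be an integer with $\varpi\nmid h$, and let $\chi:\dbR/\dbZ\to\dbC$ be a bounded measurable function satisfying
\begin{equation}\label{2.3}
\chi(\tet+1/Q)=e(h/\varpi^B)\chi(\tet).
\end{equation}
For $\psi\in\dbT_d$, put
$$G(\psi)=\sum_{1\le z\le X}\chi(\psi(z))\quad\text{and}\quad G_{\xi,m}(\psi)=\sum_{\substack{1\le z\le X\\ z\equiv\xi\mmod m}}\chi(\psi(z)).$$
Then whenever $Y\subseteq\dbT_d$ is measurable and $M$ is a power of $\varpi^b$, one has
$$\int_Y|G|^2\ll M^\eps\sum_{\xi=1}^M\int|G_{\xi,M}|^2(E_{\xi,M}1_Y)^{1-2/t}.$$
The implicit constant depends only on $d$, $\varpi$ and $\eps$.
\end{lemma}

\begin{proof}
When $z=\xi+my$, the addition of the polynomial (\ref{2.1}) to $\psi$ multiplies $\chi(\psi(z))$ by $e(h(u_0+u_1y+\ldots+u_dy^d)/\varpi^B)$. Write $m'=m\varpi^b$ and $E=E_{\xi,m}$. Since $\varpi\nmid h$, Lemma \ref{lemma2.1} gives the pointwise bound
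\begin{equation}\label{2.4}
(E|G_{\xi,m}|^t)^{2/t}\le\varpi^{b\eps}\sum_{\xi'}(E|G_{\xi',m'}|^t)^{2/t},
\end{equation}
where $\xi'$ runs over the classes modulo $m'$ with $\xi'\equiv\xi\mmod m$.

Put $r=t/(t-2)$. We show by induction that for each power $m$ of $\varpi^b$ there are functions $w_{\xi,m}\ge0$ with
\begin{equation}\label{2.5}
E_{\xi,m}(w_{\xi,m}^r)\le E_{\xi,m}1_Y\quad\text{and}\quad\int_Y|G|^2\le m^\eps\sum_{\xi=1}^m\int|G_{\xi,m}|^2w_{\xi,m}.
\end{equation}
When $m=1$ we take the weight $1_Y$. Suppose that (\ref{2.5}) holds for $m$. H\"older's inequality, applied on each coset, gives
\begin{equation}\label{2.6}
\int|G_{\xi,m}|^2w_{\xi,m}\le\int(E|G_{\xi,m}|^t)^{2/t}(E1_Y)^{1/r}.
\end{equation}
Define
$$w_{\xi',m'}=|G_{\xi',m'}|^{t-2}\bigl(E|G_{\xi',m'}|^t\bigr)^{-1/r}(E1_Y)^{1/r},$$
taking this to be $0$ where $G_{\xi',m'}$ vanishes. Then
$$E(|G_{\xi',m'}|^2w_{\xi',m'})=(E|G_{\xi',m'}|^t)^{2/t}(E1_Y)^{1/r}\quad\text{and}\quad E(w_{\xi',m'}^r)\le E1_Y.$$
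The first relation, together with (\ref{2.4}) and (\ref{2.6}), gives the second part of (\ref{2.5}) for $m'$. The second relation gives the first part, on applying $E_{\xi',m'}$ and using (\ref{2.2}). This completes the induction.

Finally, take $m=M$ in (\ref{2.5}) and (\ref{2.6}). On a coset of $\Gamma(\xi,M)$, the function $|G_{\xi,M}|$ depends only on $u_1,\ldots,u_d$ modulo $\varpi^B$, and hence
$$(E_{\xi,M}|G_{\xi,M}|^t)^{2/t}\le\varpi^{dB}E_{\xi,M}|G_{\xi,M}|^2.$$
The lemma follows, since $E_{\xi,M}1_Y$ is constant on these cosets.
\end{proof}

As a first application we record a subcritical estimate for complete Weyl sums, for which we claim no novelty. When $\phi\in\dbT_k$, write
$$F^*(\phi)=\max_I\Bigl|\sum_{x\in I}e(\phi(x))\Bigr|,$$
where $I$ runs over the intervals of integers contained in $[1,2X]$.

\begin{lemma}\label{lemma2.3}
When $2<s<2K$, one has $\int_{\dbT_k}(F^*)^s\ll X^{s/2}$.
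\end{lemma}

\begin{proof}
We apply Lemma \ref{lemma2.2} with $d=k$, $v=0$, $h=1$ and $\chi(\tet)=e(\tet)$, so that $t=2K$ and $G$ is the complete Weyl sum of length $X$. Let $\lam\ge1$, let $Y$ be the set on which $|G|\ge\lam X^{1/2}$, and put $\mu=\mes(Y)$. Since $\sum_\xi\int|G_{\xi,M}|^2=X$, H\"older's inequality yields
$$\lam^2X\mu\ll M^\eps X^{2/t}\Bigl(\int_YW\Bigr)^{1-2/t},\quad\text{where}\quad W=\sum_{\xi=1}^ME_{\xi,M}|G_{\xi,M}|^2.$$
The function $W-X$ is a sum of characters $e(\phi(x)-\phi(y))$, over certain pairs with $x\ne y$ and $x\equiv y\mmod M$. These characters are distinct, and so $\int|W-X|^2\le X^2/M$. Hence $\int_YW\le X(\mu+M^{-1/2})$.

Take $M$ to be the least power of $\varpi^b$ exceeding $\lam^{2t}$. Then either $\mu\le\lam^{-t}$, or else $\lam^2\mu\ll M^\eps\mu^{1-2/t}$. In both cases $\mu\ll\lam^{\eps-t}$, and thus $\int|G|^s\ll X^{s/2}$.

By translation invariance, the Weyl sum over any interval of length $2^j$ therefore has $L^s$-norm $O(2^{j/2})$. Each interval $I$ is a disjoint union of dyadic intervals, at most two of each length. Consequently
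$$\|F^*\|_s\ll\sum_{2^j\le2X}(X2^{-j})^{1/s}2^{j/2}\ll X^{1/2}.\qedhere$$
\end{proof}

\section{Auxiliary estimates for small fractional parts}
In this section and the next, we take $d=k-1$. Thus $t=k(k-1)$, so that $t/2=K-k$, and since $k\ge3$ we have $K\le t$. When $\psi\in\dbT_{k-1}$ and $\Delta\ge1$, put
$$\calZ(\psi;X,\Delta)=\{z\in[1,X]\cap\dbZ:\|\psi(z)\|\le\Delta/X\},$$
and let $N(\psi;X,\Delta)$ be the cardinality of this set. We fix a real number $s$ with $K-1\le s<K$, and write
$$\calM(X)=\max_{1\le X'\le X}\int_{\dbT_{k-1}}N(\psi;X',1)^s\d\psi .$$
Note that $1\le\calM(X)<\infty$. Our first lemma measures the cost of widening the tolerance from $1/X$ to $\Delta/X$.

\begin{lemma}\label{lemma3.1}
When $1\le\Delta\le n/4$, one has
$$\mes\{\psi\in\dbT_{k-1}:N(\psi;X,\Delta)\ge n\}\ll\calM(X)\Delta^kn^{\eps-s}.$$
\end{lemma}

\begin{proof}
Write $N=N(\psi;X,\Delta)$, let $Y$ be the set in question, and put $\mu=\mes(Y)$. We may suppose that $n\le X$ and $\mu\ge n^{-K}$. Let $\nu$ be the mean value of $N$ on $Y$, so that $\nu\ge n$.

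We begin by decomposing $N$. Let $\chi$ be the indicator function of the set $\{\tet:\|\tet\|\le\Delta/X\}$. For $v\ge0$ and $Q=\varpi^{v+B}$, define
$$\chi_v(\tet)=\varpi^{-v}\sum_{u=1}^{\varpi^v}\chi(\tet+u\varpi^{-v}),\quad \chi_{v,h}(\tet)=Q^{-1}\sum_{u=1}^Q\chi(\tet+u/Q)e(-hu/\varpi^B).$$
Then $\chi_{v,h}$ satisfies (\ref{2.3}), and $|\chi_{v,h}|\le\chi_{v+B}$. Moreover, the sum of $\chi_{v,h}$ over the reduced residues $h$ modulo $\varpi^B$ is $\chi_v-\chi_{v+1}$. Let $V$ be least with $\varpi^V\ge n^{K+2}$. Then
\begin{equation}\label{3.1}
N-2\Delta=\sum_{0\le v<V}\sum_h\sum_{1\le z\le X}\chi_{v,h}(\psi(z))+\sum_{1\le z\le X}\bigl(\chi_V(\psi(z))-2\Delta/X\bigr).
\end{equation}
The function $\chi_V-2\Delta/X$ has mean zero, is bounded in modulus by $\varpi^{-V}$, and has $L^1$-norm at most $4\Delta/X$. The values $\psi(z)$ are uniformly distributed modulo $1$ and pairwise independent. The last sum in (\ref{3.1}) therefore has mean square at most $4\Delta\varpi^{-V}\le\mu$. On $Y$ one has $N-2\Delta\ge N/2$, so the left hand side has $L^2(Y)$-norm at least $\frac12\nu\mu^{1/2}$. Since $\nu\ge4$, we deduce that for some $v$ and $h$, the sum $G=\sum_z\chi_{v,h}(\psi(z))$ satisfies $\nu^2\mu\ll V^2\int_Y|G|^2$.

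Let $M$ be the least power of $\varpi^b$ with $M\ge2\Delta$, and put
$$g_\xi=\sum_{\substack{1\le z\le X\\ z\equiv\xi\mmod M}}\chi_{v+B}(\psi(z))\quad\text{and}\quad\rho_\xi=E_{\xi,M}1_Y.$$
Then Lemma \ref{lemma2.2} shows that
\begin{equation}\label{3.2}
\nu^2\mu\ll n^\eps\sum_{\xi=1}^M\int g_\xi^2\rho_\xi^{1-2/t}.
\end{equation}
We claim that
\begin{equation}\label{3.3}
\sum_\xi\int g_\xi^s\le M\calM(X),\quad\sum_\xi\int g_\xi\rho_\xi\le\nu\mu,\quad\sum_\xi\int\rho_\xi=M\mu .
\end{equation}
The last relation is clear. For the first, observe that $g_\xi$ is an average of translates of the function $N_\xi$ counting the elements of $\calZ(\psi;X,\Delta)$ in the class $\xi$. This class has $X'\le\lceil X/M\rceil\le X/\Delta$ members in $[1,X]$. Thus, if $X'\ge1$, we have $N_\xi(\psi)\le N(\psi_\xi;X',1)$, where $\psi_\xi(y)=\psi(\xi+M(y-1))$. The map $\psi\mapsto\psi_\xi$ preserves measure, and so $\int g_\xi^s\le\calM(X)$. For the second relation, note that $g_\xi$ is invariant under $\Gamma(\xi,M)$, so that the sum in question equals $\int_Y\sum_\xi g_\xi$. The integrand here is an average of translates of $N$. Since $Y$ is the set on which $N\ge n$, the integral over $Y$ of any such translate is at most $\int_YN=\nu\mu$. This confirms (\ref{3.3}).

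Put $\gamma=2-2s/t$ and $\delta=(2s-2)/t-1$. These numbers are non-negative, because $t/2+1\le s\le t$. Also $2/t+\gamma+\delta=1$, and
$$g_\xi^2\rho_\xi^{1-2/t}=(g_\xi^s)^{2/t}(g_\xi\rho_\xi)^\gamma\rho_\xi^\delta .$$
By H\"older's inequality, we deduce from (\ref{3.2}) and (\ref{3.3}) that
$$\nu^2\mu\ll n^\eps(M\calM(X))^{2/t}(\nu\mu)^\gamma(M\mu)^\delta ,$$
whence $\nu^s\mu\ll n^\eps\calM(X)M^{s-t/2}$. Since $s-t/2<k$, $M\ll\Delta$ and $\nu\ge n$, the lemma follows.
\end{proof}

We turn next to those $\psi$ whose small fractional parts are explained by a rational polynomial. Given distinct integers $z_0,\ldots,z_k$, let $g(\bfz)$ be the number of $\psi\in\dbT_{k-1}$ with $\psi(z_i)\in\dbZ$ for every $i$. By the Smith normal form, this is the greatest common divisor of the $k+1$ Vandermonde determinants formed from $k$ of the $z_i$. In particular, it is unchanged when all the $z_i$ are translated by an integer.

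\begin{lemma}\label{lemma3.2}
When $Z\ge1$, one has
$$\sum_{0=z_0<z_1<\ldots<z_k\le Z}g(\bfz)\ll Z^{K-7/6}.$$
\end{lemma}

\begin{proof}
Put
$$A_0=z_2z_3\cdots z_k,\quad A_1=(z_2-z_1)(z_3-z_1)\cdots(z_k-z_1)\quad\text{and}\quad D=(A_0,A_1).$$
The determinants omitting $z_1$ and $z_0$ are obtained by multiplying $A_0$ and $A_1$ by the Vandermonde determinant of $z_2,\ldots,z_k$. Thus $g(\bfz)\le Z^{(k-1)(k-2)/2}D$. Since $\frac12(k-1)(k-2)+2k=K+1$, it suffices to show that
\begin{equation}\label{3.4}
\sum_\bfz D\ll Z^{2k-11/5+\eps}.
\end{equation}

Consider first the terms with $D\le Z^{k-7/5}$. Put $u_j=(z_j,A_1)$. Then we have $D\le u_2u_3Z^{k-3}$, and on taking a geometric mean we obtain $D\le Z^{k-11/5}(u_2+u_3)$. But $u_2$ is the greatest common divisor of $z_2$ and the non-zero integer $z_1(z_3-z_1)\cdots(z_k-z_1)$, which does not involve $z_2$. Summing first over $z_2$ and using the divisor bound, we find that $\sum_\bfz u_2\ll Z^{k+\eps}$. The same applies to $u_3$, and so these terms satisfy (\ref{3.4}).

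For the remaining terms, the fraction $A_1/A_0$ lies in $(0,1)$ and has reduced denominator less than $Z^{2/5}$. There are $O(Z^{k-6/5})$ choices for this fraction together with $z_1,z_4,\ldots,z_k$. Each choice determines integers $0<a<c\le Z^{O(1)}$ with $c(z_2-z_1)(z_3-z_1)=az_2z_3$, or equivalently
$$\bigl((c-a)z_2-cz_1\bigr)\bigl((c-a)z_3-cz_1\bigr)=acz_1^2.$$
There are consequently $O(Z^\eps)$ possibilities for $z_2$ and $z_3$. Since $D\le Z^{k-1}$, these terms also satisfy (\ref{3.4}).
\end{proof}

Let $\calE(n)$ be the set of classes in $\dbT_{k-1}$ of those real polynomials $\psi$ for which there is a polynomial $\pi\in\dbQ[z]$, of degree less than $k$, such that
\begin{equation}\label{3.5}
\pi(z)\in\dbZ\quad\text{and}\quad|\psi(z)-\pi(z)|\le1/X
\end{equation}
for at least $n/2$ integers $z\in[1,X]$.

\begin{lemma}\label{lemma3.3}
When $4k^2\le n\le X$, one has $\mes(\calE(n))\ll n^{-K}(n/X)^{1/6}$.
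\end{lemma}

\begin{proof}
Let $\psi\in\calE(n)$, with $\pi$ as above. The real numbers $z\in[1,X]$ satisfying the inequality in (\ref{3.5}) form at most $k$ intervals. One of these contains integers $y_1<\ldots<y_l$ satisfying (\ref{3.5}), with $l\ge n/(2k)\ge2k$. Let $H$ be the power of $2$ with $H\le y_l-y_1<2H$, so that $n\ll H\le X$. Since $\sum_i(y_{i+k}-y_i)\le2kH$, at least half of the $l-k$ blocks $\bfz=(y_i,\ldots,y_{i+k})$ have diameter at most $Z=16k^2H/n$.

For any such block, the polynomial $\pi$ is integral at $z_0,\ldots,z_k$. Moreover, since $|\psi-\pi|\le1/X$ on an interval of length at least $H$ containing $z_0$, we have
$$\psi(z)-\pi(z)=\sum_{j=0}^{k-1}\tet_j(z-z_0)^j,\quad\text{with}\quad\tet_j\ll X^{-1}H^{-j}.$$
Hence $\psi$ lies in a set depending only on $\bfz$ and $H$, of measure $O(g(\bfz)X^{-k}H^{k-K})$. Each $\psi\in\calE(n)$ lies in $\gg n$ of these sets, and there are at most $X$ choices for $z_0$. By Lemma \ref{lemma3.2}, we conclude that
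$$\mes(\calE(n))\ll\sum_Hn^{-1}X^{1-k}H^{k-K}(H/n)^{K-7/6}\ll n^{-K}(n/X)^{1/6}.\qedhere$$
\end{proof}

\section{Dilation by primes}
We now come to the main step of the argument. We abbreviate $\calZ(\psi;X,1)$ to $\calZ(\psi)$, and $N(\psi;X,1)$ to $N(\psi)$. By a {\it tuple} we mean an ordered $(k+1)$-tuple $\bfz=(z_0,\ldots,z_k)$ of distinct integers in $[1,X]$. For each tuple, fix one of the two primitive integral vectors $\bfd$ with
$$d_0z_0^j+\ldots+d_kz_k^j=0\quad(0\le j\le k-1).$$
When $\|\psi(z_i)\|\le1/4$ for every $i$, write $\psi(z_i)=y_i+\omega_i$, with $y_i\in\dbZ$ and $|\omega_i|\le1/4$, and put
$$J(\psi,\bfz)=d_0\omega_0+\ldots+d_k\omega_k=-(d_0y_0+\ldots+d_ky_k).$$
This is an integer depending only on $\bfz$ and the class of $\psi$ in $\dbT_{k-1}$. It vanishes precisely when the points $(z_i,y_i)$ lie on the graph of a polynomial of degree less than $k$.

\begin{lemma}\label{lemma4.1}
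Suppose that $X\ge4$, and let $q$ be a natural number. Then for all $\psi\in\dbT_{k-1}$ outside a set of measure $O(1/q)$, the following hold:
\begin{enumerate}
\item[(a)] no two elements of $\calZ(\psi)$ are congruent modulo $q$;
\item[(b)] there is no tuple $\bfz$ in $\calZ(\psi)$ for which $J(\psi,\bfz)$ is a non-zero multiple of $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $X^2/q$ pairs of distinct congruent integers in $[1,X]$, and each lies in $\calZ(\psi)$ for a set of $\psi$ of measure $4X^{-2}$. This deals with (a).

For (b), fix a tuple $\bfz$, and let $|d_i|=D$ be the largest of $|d_0|,\ldots,|d_k|$. Since $\bfd$ is primitive, the vector $(\psi(z_0),\ldots,\psi(z_k))$ is uniformly distributed on the subtorus of $(\dbR/\dbZ)^{k+1}$ annihilated by $\bfd$. On this subtorus the $k$ coordinates with index other than $i$ are independent and uniform, and given these, the last takes $D$ equally likely values. At most one of the latter gives $J(\psi,\bfz)$ a prescribed value. Thus, for each integer $j$, the set on which $\bfz$ lies in $\calZ(\psi)$ and $J(\psi,\bfz)=j$ has measure at most $(2/X)^kD^{-1}$. It is empty unless $|j|\le(k+1)D/X$, and this range contains at most $2(k+1)D/(qX)$ non-zero multiples of $q$. On summing over $j$, and over at most $X^{k+1}$ tuples, we obtain the bound $O(1/q)$.
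\end{proof}

\begin{lemma}\label{lemma4.2}
When $1\le n\le X$, one has
$$\mes\{\psi\in\dbT_{k-1}:N(\psi)\ge n\}\ll\calM(X)n^{\eps-s-1}+n^{-K}(n/X)^{1/6}.$$
\end{lemma}

\begin{proof}
We may suppose that $n$ is large in terms of $k$ and $\eps$. Put $P=n/4$ and $w=\lceil(K+1)/\eps\rceil$, and let $\calP$ be a set of $\lfloor P^{1-\eps}\rfloor$ primes in $(P/2,P]$. We apply Lemma \ref{lemma4.1} to every product $q$ of $w$ distinct primes from $\calP$. The exceptional sets have total measure
$$\ll(2|\calP|/P)^w\ll n^{-K-1}.$$
Let $Y$ consist of those $\psi$ with $N(\psi)\ge n$ that lie neither in one of these sets nor in $\calE(n)$. By Lemma \ref{lemma3.3}, it suffices to estimate $\mes(Y)$.

Suppose that $\psi\in Y$. Then $J(\psi,\bfz)\ne0$ for at least half of the tuples in $\calZ(\psi)$. For otherwise some $k$ elements of $\calZ(\psi)$ could be completed, in at least $\frac12(N(\psi)-k)$ ways, to a tuple with $J=0$. The polynomial $\pi$ interpolating the corresponding $k$ points $(z_i,y_i)$ would then show that $\psi\in\calE(n)$. Furthermore, each non-zero value $J(\psi,\bfz)$, and each difference $z_j-z_i$, has fewer than $w$ prime divisors in $\calP$.

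Let $\bfz$ be a tuple and let $\ell\in\calP$. When the $z_i$ are distinct modulo $\ell$, let $\calA(\bfz,\ell)$ be the set of $\psi\in Y$ for which $\bfz$ lies in $\calZ(\psi)$ and $J(\psi,\bfz)\ne0$. Otherwise, let $\calA(\bfz,\ell)$ be empty. For a tuple in $\calZ(\psi)$, the condition on $\ell$ excludes at most $Kw\le\frac12|\calP|$ primes. Thus
\begin{equation}\label{4.1}
\sum_\bfz\sum_{\ell\in\calP}\mes(\calA(\bfz,\ell))\gg|\calP|n^{k+1}\mes(Y).
\end{equation}

We make three observations concerning the sets $\ell\calA(\bfz,\ell)\subseteq\dbT_{k-1}$. First, multiplication by $\ell$ is injective on $\calA(\bfz,\ell)$. Indeed, two elements with the same image differ by $\pi/\ell$, for some $\pi\in\dbZ[z]$ of degree less than $k$. Since $\|\pi(z_i)/\ell\|\le2/X<1/\ell$, the polynomial $\pi$ has $k+1$ distinct roots modulo $\ell$, and so $\pi/\ell\in\dbZ[z]$. As $\dbT_{k-1}$ has dimension $k$, it follows that
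$$\mes(\ell\calA(\bfz,\ell))=\ell^k\mes(\calA(\bfz,\ell)).$$

Secondly, for a fixed tuple $\bfz$, no point $\psi^*$ lies in more than $w$ of the sets $\ell\calA(\bfz,\ell)$. For if $\psi^*=\ell\psi$ with $\psi\in\calA(\bfz,\ell)$, then since $\ell/X\le1/4$, we have
$$J(\psi^*,\bfz)=\ell J(\psi,\bfz).$$
The integer $J(\psi^*,\bfz)$ therefore has at most $w$ prime divisors in $\calP$, and $\ell$ is one of them.

Thirdly, in the same circumstances one has $\calZ(\psi)\subseteq\calZ(\psi^*;X,P)$. Thus the function $N^*=N(\psi^*;X,P)$ is at least $n$, and $\bfz$ is one of at most $(N^*)^{k+1}$ tuples determined by $\psi^*$.

On combining these observations with (\ref{4.1}), we find that
$$P^k|\calP|n^{k+1}\mes(Y)\ll\int_{N^*\ge n}(N^*)^{k+1}\d\psi^*.$$
Since $k\ge3$, we have $s\ge K-1\ge k+2$. A dyadic dissection and Lemma \ref{lemma3.1} therefore show that the last integral is $O(\calM(X)P^kn^{k+1-s+\eps})$. Hence
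$$\mes(Y)\ll\calM(X)|\calP|^{-1}n^{\eps-s}\ll\calM(X)n^{2\eps-s-1},$$
and the proof is complete.
\end{proof}

The saving of a power of $n$ allows us to eliminate $\calM(X)$ from this estimate.

\begin{theorem}\label{theorem4.3}
When $k\ge3$ and $1\le n\le X$, one has
$$\mes\{\psi\in\dbT_{k-1}:N(\psi)\ge n\}\ll n^{\eps-K-1}+n^{-K}(n/X)^{1/6}.$$
\end{theorem}

\begin{proof}
Let $n_0\ge1$ and $X'\le X$. We apply Lemma \ref{lemma4.2} with $X'$ in place of $X$, and sum over $n=2^jn_0$ $(j\ge0)$. Since $s<K$, this gives
$$\int N(\psi;X',1)^s\d\psi\le n_0^s+C\bigl(\calM(X)n_0^{-1/2}+1\bigr),$$
where $C\ge1$ depends only on $k$ and $s$. Choose $n_0=4C^2$ and take the maximum over $X'$. As $\calM(X)$ is finite, we deduce that $\calM(X)\ll1$. The theorem now follows from Lemma \ref{lemma4.2}, on taking $s=K-\eps$.
\end{proof}

\section{Large values of exponential sums}
We now pass from $f(\bfalp)$ to complete Weyl sums. The argument is a version for level sets of the shifting device in \cite[Lemma 3.1]{Woo2015}.

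\begin{proof}[The proof of Theorem \ref{theorem1.4}]
We may suppose that $X\ge4$. Let $\mu$ be the measure to be estimated, and let $U$ be the set of $\phi\in\dbT_k$ with $F^*(\phi)\ge\frac18(RX)^{1/2}$. By Lemma \ref{lemma2.3}, one has $\mes(U)\ll R^{\eps-K}$.

Fix an integer $z\in[1,X]$. The formula
$$\phi(x)=\alp_0+\alp_1(x-z)+\ldots+\alp_k(x-z)^k$$
defines a measure-preserving system of coordinates on $\dbT_k$, in which $\phi'(z)=\alp_1$. We have
$$f(\alp_2,\ldots,\alp_k)=\sum_{z<x\le z+X}e(\phi(x))e(-\alp_0-\alp_1(x-z)).$$
When $\|\alp_1\|\le1/X$, partial summation therefore gives $|f(\bfalp)|\le(1+2\pi)F^*(\phi)$. Hence
$$2\mu/X\le\mes\{\phi\in U:\|\phi'(z)\|\le1/X\}.$$
On summing over $z$, we obtain $2\mu\le\int_UN(\phi')\d\phi$.

Differentiation is a surjective homomorphism from $\dbT_k$ to $\dbT_{k-1}$, and so preserves measure. We split the last integral according to whether or not $N(\phi')<n$, and apply Theorem \ref{theorem4.3} dyadically. Thus, whenever $1\le n\le X$, one has
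$$\mu\ll nR^{\eps-K}+n^{\eps-K}+n^{1-K}(n/X)^{1/6}.$$
Put $W=\min\{R,X/R\}$ and $n=RW^{-\sigma}$. Then
$$\mu\ll R^{\eps+1-K}\bigl(W^{-\sigma}+W^{K\sigma-1}+W^{K\sigma-1/6}\bigr)\ll R^{\eps-\kap}W^{-\sigma},$$
since $K\sigma-1/6=-\sigma$. This completes the proof.
\end{proof}

\section{The circle method at the convexity barrier}
Let $c_{ij}$ $(1\le i\le2\kap,\ 2\le j\le k)$ be non-zero integers. When $\bfn=(n_2,\ldots,n_k)\in\dbZ^{k-1}$, denote by $\Upsilon(\bfn;X)$ the number of integral solutions of the system
\begin{equation}\label{6.1}
\sum_{i=1}^{2\kap}c_{ij}x_i^j=n_j\quad(2\le j\le k),
\end{equation}
with $1\le x_i\le X$. The number of variables here is exactly twice the total degree. Write
$$S_i(q,\bfa)=\sum_{x=1}^qe\Bigl(\sum_{j=2}^kc_{ij}a_jx^j/q\Bigr)\quad\text{and}\quad v_i(\bfbet)=\int_0^1e\Bigl(\sum_{j=2}^kc_{ij}\bet_jx^j\Bigr)\d x,$$
and define the singular series and the singular integral by
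\begin{align*}
\grS(\bfn)&=\sum_{q=1}^\infty\sum_{\substack{1\le a_2,\ldots,a_k\le q\\ (q,a_2,\ldots,a_k)=1}}e(-\bfn\cdot\bfa/q)\prod_{i=1}^{2\kap}q^{-1}S_i(q,\bfa),\\
\grJ(\bfu)&=\int_{\dbR^{k-1}}e(-\bfu\cdot\bfbet)\prod_{i=1}^{2\kap}v_i(\bfbet)\d\bfbet .
\end{align*}
By \cite[Theorems 7.1 and 7.3]{Vau1997}, in these expressions one has
$$S_i(q,\bfa)\ll q^{1-1/k+\eps}\quad\text{and}\quad v_i(\bfbet)\ll(1+|\bfbet|)^{-1/k}.$$
Since $2\kap/k=k+1-2/k\ge k+\frac13$, both the series and the integral converge absolutely and uniformly. Truncating them at $q\le L$ and $|\bet_j|\le L$ incurs errors $O(L^{-1/4})$.

\begin{theorem}\label{theorem6.1}
Let $k\ge3$. There is a number $A=A(k)$ such that, uniformly in $\bfn$, one has
$$X^{-\kap}\Upsilon(\bfn;X)=\grS(\bfn)\grJ(n_2X^{-2},\ldots,n_kX^{-k})+\Omega(\bfn;X)+O(X^{-1/(16k)}),$$
where
$$\sum_{\bfn\in\dbZ^{k-1}}|\Omega(\bfn;X)|^A\ll1.$$
In particular, when $\eta>0$, there are only $O(\eta^{-A})$ vectors $\bfn$ with $|\Omega(\bfn;X)|\ge\eta$.
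\end{theorem}

\begin{proof}
We may suppose that $X$ is large. Put $f_i(\bfalp)=f(c_{i2}\alp_2,\ldots,c_{ik}\alp_k)$ and $\calF=f_1f_2\cdots f_{2\kap}$, so that $\Upsilon(\bfn;X)$ is the $\bfn$-th Fourier coefficient of $\calF$. Let $L=X^{1/(4k)}$. We take $\grM$ to be the union in $(\dbR/\dbZ)^{k-1}$ of the disjoint boxes
$$\|\alp_j-a_j/q\|\le LX^{-j}\quad(2\le j\le k),$$
with $1\le a_j\le q\le L$ and $(q,a_2,\ldots,a_k)=1$, and we write $\grm$ for the complement.

On such a box, with $\alp_j=a_j/q+\bet_jX^{-j}$, it follows from \cite[Theorem 7.2]{Vau1997} that
$$f_i(\bfalp)=Xq^{-1}S_i(q,\bfa)v_i(\bfbet)+O(L^2).$$
Since $\mes(\grM)\ll L^{2k-1}X^{-\kap}$, the major arcs contribute
$$X^\kap\bigl(\grS(\bfn)\grJ(n_2X^{-2},\ldots,n_kX^{-k})+O(L^{-1/4}+L^{2k+1}X^{-1})\bigr)$$
to $\Upsilon(\bfn;X)$. The asserted formula therefore holds with
$$\Omega(\bfn;X)=X^{-\kap}\int_\grm\calF(\bfalp)e(-\bfn\cdot\bfalp)\d\bfalp .$$

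By the form of Weyl's inequality in \cite[Theorem 5.1]{Bak1986}, there is a number $\tau=\tau(k)\in(0,\frac12)$ with the following property. If $|f(\bfalp)|>X^{1-\tau}$, then some natural number $q\le X^{1/(5k)}$ satisfies $\|q\alp_j\|\le X^{1/(5k)-j}$ $(2\le j\le k)$. On applying this to $f_i$, and multiplying $q$ by $|c_{i2}\cdots c_{ik}|$, we see that $|f_i(\bfalp)|\le X^{1-\tau}$ on $\grm$.

When $1\le R\le X^{1-2\tau}$, one has $\min\{R,X/R\}\ge R^{2\tau}$. Since $f_i$ has the same distribution as $f$, Theorem \ref{theorem1.4} shows that the set on which $|f_i|^2\ge RX$ then has measure $O(R^{\eps-\kap-2\tau\sigma})$. A dyadic dissection yields
\begin{equation}\label{6.2}
\int_\grm|f_i(\bfalp)|^{2\kap+2\tau\sigma}\d\bfalp\ll X^{\kap+\tau\sigma}.
\end{equation}
Put $r=1+\tau\sigma/\kap$. By (\ref{6.2}) and H\"older's inequality, the function $X^{-\kap}\calF1_\grm$ has $L^r$-norm $O(1)$. Its Fourier coefficients are the numbers $\Omega(\bfn;X)$, and $1<r<2$. The Hausdorff--Young inequality now gives the required bound, with $A=r/(r-1)$.
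\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.3}]
Theorem \ref{theorem6.1} shows that $\Upsilon(\bfn;X)\ll X^\kap$ for every $\bfn$. On taking $c_{ij}=(-1)^i$ and $\bfn=\mathbf0$, we obtain $T_{\kap,k}(X)\ll X^\kap$. The upper bound for other values of $s$ follows from H\"older's inequality and the trivial estimate $|f(\bfalp)|\le X$.

For the lower bound, note that $T_{1,k}(X)=X$. H\"older's inequality gives $T_{s,k}(X)\gg X^s$, directly when $s\ge1$, and by interpolation between the exponents $s$ and $\kap$ when $s<1$. Finally, the region $\|\alp_j\|\le(10k)^{-1}X^{-j}$ $(2\le j\le k)$ contributes $\gg X^{2s-\kap}$.
\end{proof}

\section{Local densities and the representation of pairs}
Henceforth we take $k=3$, $c_{i2}=b_i$ and $c_{i3}=a_i$. Then (\ref{6.1}) is the system (\ref{1.1}), with $\bfn=(n,m)$. We begin by recalling the meaning of the local factors.

By Fourier inversion, the function $\grJ$ is the continuous density of the image of Lebesgue measure on $[0,1]^{10}$ under $(\Phi,\Tet)$. The inverse function theorem shows that $\grJ(\bfu)>0$ whenever the fibre over $\bfu$ has a non-singular point in $(0,1)^{10}$.

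Likewise, one has $\grS(\bfn)=\prod_p\grS_p(\bfn)$, where $\grS_p$ is the part of the singular series in which $q$ is a power of $p$. The series $\grS_p$ is the absolutely convergent Fourier series on $\dbZ_p^2$ of the image of Haar measure on $\dbZ_p^{10}$. It is therefore the continuous density of this image, and it is positive whenever the fibre has a non-singular point in $\dbZ_p^{10}$. The estimates preceding Theorem \ref{theorem6.1} show also that
\begin{equation}\label{7.1}
\sum_p\sup_\bfn|\grS_p(\bfn)-1|<\infty .
\end{equation}

\begin{lemma}\label{lemma7.1}
Suppose that the system $\Tet(\bfx)=\Phi(\bfx)=0$ has a non-zero solution in each $p$-adic field. Then $\grS(n,m)\gg1$, uniformly for admissible pairs $(m,n)$.
\end{lemma}

\begin{proof}
The image of $\dbZ_p^{10}$ under $(\Phi,\Tet)$ is compact. By (\ref{7.1}) and continuity, it therefore suffices to show that for each $p$, every non-empty fibre in $\dbZ_p^{10}$ has a non-singular point. Each such fibre contains a point $\bfx\ne\mathbf0$, the fibre over the origin by hypothesis, and then $\nabla\Phi(\bfx)\ne\mathbf0$.

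Suppose that $\bfx$ is singular. Then for some $\lam\in\dbQ_p$ one has $3a_ix_i^2=2\lam b_ix_i$ for every $i$, and $\lam\ne0$ because $\bfx\ne\mathbf0$. The Hessian of $\Tet-\lam\Phi$ at $\bfx$ is diagonal, with entries $6a_ix_i-2\lam b_i=\pm2\lam b_i$, and so is non-degenerate. Its restriction to the hyperplane annihilated by $\nabla\Phi(\bfx)$ has rank at least $8$.

Choose analytic coordinates $\bfy$, centred at $\bfx$, on the nine-dimensional manifold $\Phi=\Phi(\bfx)$. In these coordinates we have $\Tet-\Tet(\bfx)=\Psi(\bfy)+O(|\bfy|_p^3)$, where $\Psi$ is a quadratic form of rank at least $8$. Such a form has a non-singular $p$-adic zero $\bfy_0$. Substitute $p^j\bfy$ for $\bfy$ and divide by $p^{2j}$. When $j$ is large, Hensel's lemma supplies a non-singular zero of the resulting function near $\bfy_0$. This gives a non-singular point of the fibre in $\dbZ_p^{10}$, as required.
\end{proof}

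\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Take a non-singular real solution $\bfx$ of $\Tet=\Phi=0$. If $x_i=0$, then both gradients have vanishing $i$-th component, and so the $i$-th coordinate vector is tangent at $\bfx$ to the manifold of solutions. By moving in the direction of the sum of these vectors, we may suppose that no $x_i$ is zero. After rescaling, and changing the signs of some $x_i$ and $a_i$, we may suppose that $\bfx\in(0,1)^{10}$. Hence $\grJ(0,0)>0$. By Lemma \ref{lemma7.1}, there is a number $\eta>0$ such that $\grS(n,m)\grJ(0,0)\ge2\eta$ for every admissible pair.

Let $\calE$ be any finite set of admissible pairs for which (\ref{1.1}) has only finitely many integral solutions. For each such pair, as $X\to\infty$, one has
$$X^{-5}\Upsilon(n,m;X)\to0\quad\text{and}\quad\grJ(nX^{-2},mX^{-3})\to\grJ(0,0).$$
When $X$ is large enough, therefore, we have $|\Omega(n,m;X)|\ge\eta$ for every $(m,n)\in\calE$. Theorem \ref{theorem6.1} now shows that $\calE$ has $O(\eta^{-A})$ elements. This bound does not depend on $\calE$, and the theorem follows.
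\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
For part (i), put $X=\lfloor(N/5)^{1/3}\rfloor$, and let $r(m,n)$ be the number of solutions of (\ref{1.2}) with $s=5$ and $1\le x_i\le X$. Then $\sum r(m,n)=X^5$, while Theorem \ref{theorem1.3} gives $\sum r(m,n)^2=T_{5,3}(X)\ll X^5$. By Cauchy's inequality, one has $r(m,n)>0$ for $\gg X^5\gg N^{5/3}$ pairs.

For part (ii), take $a_i=b_i=1$. In each $p$-adic field a sum of five squares has a non-trivial zero $\bfy$, and then $(\bfy,-\bfy)$ is a zero of both $\Tet$ and $\Phi$. Thus Lemma \ref{lemma7.1} applies. Next, consider the compact set
$$\mathcal K=\{(u_2,u_3):\tfrac1{64}\le u_3\le\tfrac18,\ 1+\eta\le u_2^3/u_3^2\le10-\eta\}.$$
As $\tet$ runs over $(0,1)$, the ratio $(1+9\tet^2)^3/(1+9\tet^3)^2$ takes every value in $(1,10)$. Each point of $\mathcal K$ is therefore the image under $(\Phi,\Tet)$ of a point $c(1,\tet,\ldots,\tet)$, with $0<c\le\frac12$ and $0<\tet<1$. Such a point is non-singular, since it has two distinct non-zero coordinates. Hence $\grJ\gg_\eta1$ on $\mathcal K$.

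Let $X$ be a power of $2$. The pairs under consideration with $X/4<m^{1/3}\le X/2$ satisfy $(nX^{-2},mX^{-3})\in\mathcal K$. By Theorem \ref{theorem6.1}, all but $O_\eta(1)$ of them have $\Upsilon(n,m;X)>0$. The range $1\le m\le N$ is covered by $O(\log N)$ values of $X$, and this completes the proof.
\end{proof}

\end{document}
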